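\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate,colonequals,mathrsfs}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathscr F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Almost sure mixing and thermalization of Haar-random Floquet circuits in dimension two and higher}
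\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a time-periodic brickwork circuit on $\Z^d$, $d\ge 2$, with independent Haar-random gates is almost surely mixing, provided that the local dimension $q$ satisfies $q^{2^{d-2}}\ge Q_0$ for an absolute constant $Q_0$.
Local correlations are square-summable in time, and the evolution of traceless operators has purely absolutely continuous spectrum.
In particular, there is no nontrivial quasi-local integral of motion, even though a typical circuit contains regions that are arbitrarily close to being decoupled.
We deduce that random product states relax to infinite temperature, and that most Floquet eigenstates in a large box are locally thermal.
The proof bounds the resolvent one slab at a time, using Weyl's disks and a Lyapunov function for oriented percolation.
\end{abstract}

\maketitle

\section{Introduction}

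\subsection{Random Floquet circuits}

Fix integers $d\ge2$ and $q\ge2$, and place a copy of $\C^q$ at each site of $\Z^d$.
A \defi{local operator} is an operator acting on finitely many sites.
Let $\tau$ be the normalized trace on local operators; this is the state of infinite temperature.
Let $\HH$ be the completion of the space of local operators for the inner product $\ip AB\colonequals\tau(A^*B)$, and write $\|\cdot\|$ for its norm.
For a finite set $S\subset\Z^d$, let $\HH_S$ be the span of the tensor products of traceless one-site operators, one at each site of $S$.
The orthogonal complement of $1$ in $\HH$ is
\[
	\HH^\circ=\bigoplus_{S\ne\emptyset}\HH_S .
\]

A \defi{cube} is a set $v+\{0,1\}^d$ in which all coordinates of the \defi{corner} $v\in\Z^d$ have the same parity.
The even cubes partition $\Z^d$, and so do the odd cubes.
Choose for each cube $C$ a unitary operator $U_C$ on the sites of $C$, called a \defi{gate}.
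For $j\in\{0,1\}$, let $\alpha_j$ be the automorphism that applies $A\mapsto U_C^*AU_C$ for all cubes $C$ of parity $j$.
One period of the \defi{Floquet circuit} is $\alpha\colonequals\alpha_1\alpha_0$.
The same gates are used in every period.
The maps $\alpha_0,\alpha_1,\alpha$ extend to unitary operators on $\HH$ preserving $\HH^\circ$.
The circuit is \defi{mixing} if $\ip B{\alpha^tA}\to0$ as $t\to\infty$ for all $A,B\in\HH^\circ$.

\begin{question}\label{Q:main}
If the gates are independent and Haar-distributed, is the circuit mixing with probability $1$?
\end{question}

This is a form of the ergodic hypothesis for disordered quantum lattice systems.
It is widely believed that almost all locally interacting systems are ergodic (see the introduction of \cite{KBP}), and De Roeck and Huveneers \cite{DH} gave a heuristic argument that many-body localization is unstable when $d\ge2$.
We know of no pair $(d,q)$ for which Question~\ref{Q:main} had been answered.
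We answer it positively for all but finitely many pairs $(d,q)$ with $d,q\ge2$.

\subsection{Decay of correlations}

Put
\[
	Q\colonequals q^{2^{d-2}} .
\]
For nonempty finite sets $S,S'\subset\Z^d$, let $\dist(S,S')$ be the largest value of $|\max_S\lambda-\max_{S'}\lambda|$ as $\lambda$ runs over the $2d$ coordinate functions $\pm x_1,\ldots,\pm x_d$.

\begin{theorem}\label{T:mixing}
There is an absolute constant $Q_0$ with the following property.
Suppose that $Q\ge Q_0$ and that the gates are independent and Haar-distributed.
\begin{enumerate}[\upshape (a)]
\item\label{I:sum}
Let $S$ and $S'$ be nonempty sets of at most $k$ sites each.
If $A\in\HH_S$ and $B\in\HH_{S'}$ are unit vectors, then
\[
	\E\sum_{t\in\Z}|\ip B{\alpha^tA}|^2\le 2^{16k+5}\,4^{-\dist(S,S')} .
\]
\item\label{I:ac}
Almost surely, $\alpha$ has purely absolutely continuous spectrum on $\HH^\circ$.
In particular, the circuit is almost surely mixing.
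\end{enumerate}
\end{theorem}

Part~\eqref{I:ac} implies that almost surely the only eigenvectors of $\alpha$ in $\HH$ are the scalars.
Thus the circuit has no nontrivial quasi-local integral of motion, however slowly its tails are allowed to decay.
The hypothesis $Q\ge Q_0$ covers all large $q$ when $d=2$, and every $q\ge2$ when $d$ is large.

\begin{remark}
We have not computed $Q_0$, and the value that the proof would give is large.
In particular, the theorem says nothing about qubits on $\Z^2$ or $\Z^3$.
\end{remark}

\subsection{Thermalization}

Let $\Pi_k$ be the projection of $\HH$ onto $\bigoplus_{0<\#S\le k}\HH_S$.
A \defi{random product state} is the state $\omega$ defined by independent uniformly random unit vectors in $\C^q$, one for each site, chosen independently of the gates.
Let $U^{(m)}$ be the unitary operator describing one period of the circuit in the box $[-m,m]^d$, obtained by discarding the gates whose cubes do not lie in the box.

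\begin{theorem}\label{T:thermal}
Under the hypotheses of Theorem~\ref{T:mixing}, almost every circuit has the following properties for every traceless local operator $A$.
\begin{enumerate}[\upshape (a)]
\item\label{I:growth}
For each $k$, we have $\sum_{t\in\Z}\|\Pi_k\alpha^tA\|^2<\infty$.
\item\label{I:product}
For a random product state, $\E_\omega|\omega(\alpha^tA)|^2\to0$ as $t\to\infty$.
\item\label{I:eigen}
For any orthonormal eigenbasis $e_1,\ldots,e_n$ of $U^{(m)}$, the average of $|\ip{e_i}{Ae_i}|^2$ over $i$ is $O(m^{-1/2})$ as $m\to\infty$.
The implied constant depends on $A$ and on the circuit.
\end{enumerate}
\end{theorem}

By~\eqref{I:product}, the density matrix of any finite region converges in probability to the maximally mixed one, with no averaging over time.
Hence the entanglement entropy of the region converges in probability to its maximum.
Part~\eqref{I:eigen} is the weak eigenstate thermalization hypothesis for this model.
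Theorems \ref{T:mixing} and~\ref{T:thermal} are proved in Section~\ref{S:proofs}.

\subsection{Rare regions}

Haar measure gives positive mass to every neighborhood of the identity, so no hypothesis that makes all gates uniformly scrambling can hold.
This affects the conclusion as well as the proof.
Let $A$ be a traceless unitary at one site.
If the two gates touching that site are within $1/(8t)$ of the identity in operator norm, then $\|\alpha A-A\|\le1/(2t)$, so $|\ip A{\alpha^tA}|\ge1/2$.
This event has probability at least a negative power of $t$.
Therefore the mean square correlation decays no faster than a power of $t$, and a typical circuit contains local operators with arbitrarily long lifetimes.
The main task is to show that none of these lifetimes is infinite.

\subsection{Earlier work}

The closest result is due to Farshi, Richter, Toniolo, Pal, and Masanes \cite{FRTPM}.
They studied the same architecture for $d=q=2$ with uniformly random Clifford gates, and proved that a one-site Pauli operator reaches the boundary of its light cone at all times with probability at least $0.44$.
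Their model is not mixing, since almost surely some site is touched only by identity gates.
We use their observation that the boundary of the light cone meets each gate only once, so that it evolves by oriented percolation even though the circuit is periodic.
For circuits resampled at each time step, the description of an operator's boundary as a random growth process is in \cite{NVH}.

Chan, De Luca, and Chalker \cite{CDC1,CDC2} analyzed random Floquet circuits in the limit $q\to\infty$.
At fixed $q$, mixing has been proved for special families of gates, such as dual-unitary gates \cite{BKP} and translation-invariant Clifford automata \cite{KR}.
Perturbations of dual-unitary circuits are studied in \cite{KBP}, with rigorous results for dilute perturbations in the presence of noise.

\subsection{The method}

Percolation controls only the part of an operator that never falls behind the light cone.
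The remaining part revisits gates, so independence is lost, and it can interfere with the first part.
To deal with this, we replace time by a spectral parameter and move an absorbing wall to the right, one slab at a time.
The wave absorbed by the wall is independent of the gates beyond it.
When the wall moves, all multiple reflections from the system on the left are controlled by one inequality, which comes from unitarity (Lemma~\ref{L:Weyl}).
The resulting error involves only the new gates that the absorbed wave meets.
A nearly trivial gate therefore enters through a negative moment, and not through a supremum.

The inequality is an operator-valued version of Weyl's nested disks \cite{Weyl}.
Proving absolute continuity by a recursive bound on moments of a Green function is familiar from the Anderson model on a tree \cite{Klein,FHS}.
Here the gain in the recursion comes from the transverse growth of the operator, and this is where we need $d\ge2$.

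\section{A Lyapunov function for oriented percolation}

Throughout the paper,
\[
	\theta\colonequals2^{-32}.
\]
Let $\YY$ be the collection of nonempty finite sets of integers all having the same parity.
For $Y\subset\Z$, put $N(Y)\colonequals(Y-1)\cup(Y+1)$.
Given $Y\in\YY$ and $B\subseteq Y$, call $Y'\in\YY$ a \defi{successor} of $(Y,B)$ if
\[
	N(Y\setminus B)\subseteq Y'\subseteq N(Y).
\]
For $\phi\colon\YY\to[0,\infty]$, let $\phi(Y,B)$ be the maximum of $\phi$ over the successors of $(Y,B)$.
It is nondecreasing in $B$.
Define $(\PP\phi)(Y)\colonequals\E\,\phi(Y,B)$, where $B$ contains each element of $Y$ independently with probability $\theta$.
The operator $\PP$ is monotone, positively homogeneous, and countably subadditive.

The following lemma is a variant of the contour argument for oriented percolation; see \cite{Durrett}.

\begin{lemma}\label{L:contours}
Let $\phi(Y)=\theta^{\#Y}$.
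Then $(\PP^s\phi)(Y)\le2\cdot32^{-2s-4}$ for all $s\ge0$ and $Y\in\YY$.
\end{lemma}

\begin{proof}
We may assume that $Y$ consists of even integers.
Mark each point $(y,i)\in\Z^2$ with $y+i$ even independently with probability $\theta$.
A \defi{history} is a sequence $Y=Y_0,Y_1,\ldots,Y_s$ in which $Y_{i+1}$ is a successor of $(Y_i,B_i)$, where $B_i$ is the set of $y\in Y_i$ such that $(y,i)$ is marked.
By induction on $s$,
\begin{equation}\label{E:histories}
	(\PP^s\phi)(Y)\le\E\max_{\text{histories}}\theta^{\#Y_s}.
\end{equation}

Identify $(y,i)$ with the square $\{(a,b):|a-y|+|b-i|\le1\}$.
These squares tile the plane, and $(y,i)$ shares an edge with each of $(y\pm1,i\pm1)$.
Given a history, let $H$ be the set of squares $(y,i)$ with $y\in Y_i$.
Every edge-connected component of $H$ contains a square of row $0$.
The outer boundary of a component is a simple closed polygon $\gamma$; let $|\gamma|$ be its number of edges.
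Each edge of $\gamma$ separates a square of the component from a square not in $H$.

Each edge has horizontal displacement $\pm1$ and $\gamma$ is closed, so exactly half of the edges have the inside of $\gamma$ below them.
Let $\sigma(\gamma)$ be the set of squares lying immediately below these edges.
A square has two upper edges, so $\#\sigma(\gamma)\ge|\gamma|/4$.
If $(y,i)\in\sigma(\gamma)$, then one of $(y\pm1,i+1)$ is not in $H$, so either $i=s$ or $(y,i)$ is marked.

Define $\gamma_1,\ldots,\gamma_r$ as follows.
As long as some square of $Y\times\{0\}$ is not surrounded by the polygons already chosen, take the leftmost such square, and choose the outer boundary of its component.
The sets $\sigma(\gamma_j)$ are disjoint, since they lie in different components.
Every component of $H$ lies inside some $\gamma_j$.
Since $H$ meets both row $0$ and row $s$, some $\gamma_j$ has at least $2s+4$ edges.

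Now fix a sequence of polygons that can arise in this way, and suppose that $\bigcup_j\sigma(\gamma_j)$ has $a$ squares in row $s$ and $b$ squares in lower rows.
For any history producing this sequence, $\theta^{\#Y_s}\le\theta^a$, and the $b$ lower squares are marked.
So the sequence contributes to the right side of~\eqref{E:histories} at most
\[
	\theta^{a+b}\le\prod_j256^{-|\gamma_j|}\le32^{-2s-4}\prod_j8^{-|\gamma_j|}.
\]
Each $\gamma_j$ surrounds a square determined by the preceding polygons, and at most $\ell\,3^\ell$ polygons of length $\ell$ surround a given square.
Since $\sum_{\ell\ge4}\ell(3/8)^\ell\le\sum_{\ell\ge4}\ell2^{-\ell}=5/8$, the total is at most $32^{-2s-4}\sum_{r\ge1}(5/8)^r\le2\cdot32^{-2s-4}$.
\end{proof}

\begin{proposition}\label{P:Lyapunov}
There is a function $h\colon\YY\to(0,1]$ such that
\[
	h(Y)\ge\theta^{\#Y}\qquad\text{and}\qquad(\PP h)(Y)\le h(Y)/256
\]
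for all $Y\in\YY$.
\end{proposition}

\begin{proof}
With $\phi$ as in Lemma~\ref{L:contours}, put $h\colonequals\sum_{s\ge0}256^s\PP^s\phi$.
Then $\phi\le h\le2\cdot32^{-4}\sum_s4^{-s}\le1$, and $\PP h\le\sum_{s\ge0}256^s\PP^{s+1}\phi\le h/256$.
\end{proof}

\section{The front of an operator}

\subsection{Transmitting gates}\label{S:transmitting}

A \defi{face} of a cube $C$ is one of the $2d$ halves of $C$ on which some coordinate $x_i$ is constant.
Let $L$ be such a face and let $L'\colonequals C\setminus L$.
Split $L'$ into halves $L'_1$ and $L'_2$ according to the value of $x_{i+1}$, with indices taken modulo $d$.
The sites of each half carry a Hilbert space of dimension $Q$.

For $X\subseteq C$, let $\pi_X$ be the orthogonal projection onto the operators on $C$ that act as the identity on $X$.
Let $\Delta_L$ be the projection onto the sum of the ranges of the commuting projections $\pi_{L'_1}$ and $\pi_{L'_2}$.
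Thus $\Delta_L$ retains $\HH_S$ exactly when $S$ misses at least one half of $L'$.
For a gate $U$, define
\[
	\delta_L(U)\colonequals\max_A\|\Delta_L(U^*AU)\|^2,\qquad
	\nu_L(U)\colonequals\max_A\|\pi_{L'}(U^*AU)\|^2,\qquad
	\kappa_L(U)\colonequals\frac{\nu_L(U)^{1/2}}{1-\nu_L(U)},
\]
where $A$ ranges over the traceless operators on $L$ with $\|A\|=1$.
We have $0\le\nu_L\le\delta_L\le1$.
Also $\nu_L(U^*)=\nu_L(U)$, because these are the squared norms of two mutually adjoint maps.

Call a family of independent random gates \defi{transmitting} if, for every cube $C$ and every face $L$ of $C$,
\begin{equation}\label{E:transmitting}
	\E\,\delta_L(U_C)\le\theta,\qquad\E\,\delta_L(U_C^*)\le\theta,\qquad\E\,\kappa_L(U_C)^2\le\theta^2 .
\end{equation}
In this section and the next, we assume only that the gates are transmitting.
In particular, almost surely $\nu_L(U_C)<1$ for all $C$ and $L$.
Haar-random gates are treated in Section~\ref{S:Haar}.

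\subsection{Notation}

For $x\in\Z$, let $\CC_x$ be the set of cubes whose corner has first coordinate $x$.
These cubes have the parity of $x$, and they tile the slab $\{x,x+1\}\times\Z^{d-1}$.
For $C\in\CC_x$, write $\Delta_C,\delta_C,\nu_C,\kappa_C$ for the objects of Section~\ref{S:transmitting} attached to $U_C$ and to the \defi{left face} $x_1=x$ of $C$.
Let $\FF_x$ be the $\sigma$-algebra generated by the gates of the cubes in $\bigcup_{x'<x}\CC_{x'}$.
The gates of $\CC_x$ are independent of $\FF_x$.

For a nonempty finite set $S$, let $x(S)\colonequals\max_Sx_1$.
The \defi{front} of $S$ is the set of cubes of $\CC_{x(S)}$ that meet $S$.
Let $\LL_x$ be the closed span of the $\HH_S$ with $x(S)=x$.
For a nonempty finite $F\subset\CC_x$, let $\LL_{x,F}\subset\LL_x$ be the closed span of those $\HH_S$ for which the front is $F$.
Write $\Phi_F$ for the component in $\LL_{x,F}$ of a vector $\Phi\in\LL_x$.

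Let $Y(F)\in\YY$ be the set of second coordinates of the corners of the cubes in $F$.
With $h$ as in Proposition~\ref{P:Lyapunov}, put
\[
	w(F)\colonequals h(Y(F))^{1/2},\qquad\nu_F\colonequals\prod_{C\in F}\nu_C,\qquad\kappa_F\colonequals\prod_{C\in F}\kappa_C .
\]
Then
\begin{equation}\label{E:weights}
	\theta^{\#F/2}\le w(F)\le1\qquad\text{and}\qquad\frac{\nu_F^{1/2}}{1-\nu_F}\le\kappa_F ,
\end{equation}
the latter because $1-\nu_F\ge\prod_{C\in F}(1-\nu_C)$.
For $\Phi\in\LL_x$, define
\[
	\|\Phi\|_w^2\colonequals\sum_Fw(F)\|\Phi_F\|^2,\qquad K(\Phi)^2\colonequals\sum_F\kappa_F\|\Phi_F\|^2 .
\]
The weight $w$ is deterministic, whereas $K$ depends on the gates of $\CC_x$ and may be infinite.

\subsection{Transmission and reflection}\label{S:scattering}

Define a unitary operator $W$ on $\HH^\circ\oplus\HH^\circ$ by
\[
	W(\psi_0,\psi_1)\colonequals(\alpha_1\psi_1,\alpha_0\psi_0).
\]
Then $W^{2t}(A,0)=(\alpha^tA,0)$.
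Let $\LL_x^+$ be the copy of $\LL_x$ in the summand with index $j\equiv x\pmod2$, and let $\LL_x^-$ be the copy in the other summand.
We use the notation of the previous subsection for both copies.

If $j\equiv x\pmod 2$, then $\alpha_j$ preserves $\LL_x\oplus\LL_{x+1}$.
Hence
\begin{equation}\label{E:scattering}
	W(\LL_x^+\oplus\LL_{x+1}^-)=\LL_x^-\oplus\LL_{x+1}^+,
\end{equation}
and the restriction of $W$ to $\LL_x^+\oplus\LL_{x+1}^-$ is $\FF_{x+1}$-measurable.
For $\xi\in\LL_x^+$, write
\[
	W\xi=R_x\xi+T_x\xi\qquad\text{with }R_x\xi\in\LL_x^-\text{ and }T_x\xi\in\LL_{x+1}^+ .
\]
Thus $\|R_x\xi\|^2+\|T_x\xi\|^2=\|\xi\|^2$.

The space $\LL_{x,F}$ is a tensor product.
One factor is the space of all operators on the half-space $x_1<x$, on which $\alpha_j$ acts unitarily.
There is one further factor for each $C\in F$, namely the space of traceless operators on the left face of $C$.
On that factor, $R_x$ acts by $A\mapsto\pi_{L'}(U_C^*AU_C)$, where $L'$ is the right face of $C$.
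Therefore
\begin{equation}\label{E:reflection}
	R_x\LL_{x,F}^+\subseteq\LL_{x,F}^-\qquad\text{and}\qquad\|R_x\xi_F\|^2\le\nu_F\|\xi_F\|^2 .
\end{equation}

\begin{remark}\label{R:reversal}
Interchanging the two summands of $\HH^\circ\oplus\HH^\circ$ interchanges $\LL_x^+$ and $\LL_x^-$, and it turns $W^*$ into the operator $W$ built from the gates $U_C^*$.
These gates are again transmitting, and they have the same $\kappa_C$.
So each statement below about $W$ has a counterpart for $W^*$, with the signs $\pm$ reversed.
\end{remark}

\subsection{Lemmas}

The first lemma is deterministic.
It will bound the effect of all reflections from the left, without any information on how they are produced.

\begin{lemma}\label{L:Weyl}
Suppose that $\Phi,\xi\in\LL_x^+$ satisfy $K(\Phi)<\infty$ and $\|\xi-\Phi\|\le\|R_x\xi\|$.
Then
\begin{enumerate}[\upshape (a)]
\item\label{I:Weyl T} $\|T_x(\xi-\Phi)\|\le3K(\Phi)$, and
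\item\label{I:Weyl R} $|\ip\Psi{R_x\xi}|\le4K(\Psi)K(\Phi)$ for all $\Psi\in\LL_x^-$ with $K(\Psi)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Drop the subscript $x$, and let $\zeta=\xi-\Phi$.
By~\eqref{E:reflection}, $\|T\zeta\|^2\ge\sum_F(1-\nu_F)\|\zeta_F\|^2$.
For $u\in\LL_x^-$ with $K(u)<\infty$, the Cauchy--Schwarz inequality and~\eqref{E:weights} now give
\begin{equation}\label{E:CS}
	|\ip u{R\zeta}|\le\sum_F\nu_F^{1/2}\|u_F\|\,\|\zeta_F\|
	\le\Bigl(\sum_F\frac{\nu_F}{1-\nu_F}\|u_F\|^2\Bigr)^{1/2}\|T\zeta\|\le K(u)\|T\zeta\| .
\end{equation}
\begin{enumerate}[\upshape (a)]
\item
By hypothesis, $\|\zeta\|\le\|R\Phi+R\zeta\|$.
Since $\|R\Phi\|\le K(\Phi)$ and $K(R\Phi)\le K(\Phi)$, inequality~\eqref{E:CS} with $u=R\Phi$ yields
\[
	\|T\zeta\|^2=\|\zeta\|^2-\|R\zeta\|^2\le\|R\Phi\|^2+2|\ip{R\Phi}{R\zeta}|\le K(\Phi)^2+2K(\Phi)\|T\zeta\| .
\]
Hence $\|T\zeta\|\le(1+\sqrt2)K(\Phi)$.
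\item
We have $|\ip\Psi{R\Phi}|\le\sum_F\kappa_F\|\Psi_F\|\,\|\Phi_F\|\le K(\Psi)K(\Phi)$.
By~\eqref{E:CS} and part~\eqref{I:Weyl T}, $|\ip\Psi{R\zeta}|\le3K(\Psi)K(\Phi)$.\qedhere
\end{enumerate}
\end{proof}

For a complex random variable $Z$, write $[Z]_p\colonequals(\E|Z|^p)^{1/p}$.

\begin{lemma}\label{L:average}
Let $\Phi$ be an $\FF_x$-measurable random vector in $\LL_x^+$ or $\LL_x^-$.
\begin{enumerate}[\upshape (a)]
\item\label{I:K} We have $[K(\Phi)]_4\le2^{-8}\,[\|\Phi\|_w]_4$.
\item\label{I:T} If $\Phi\in\LL_x^+$, then $[\|T_x\Phi\|_w]_4\le\frac14\,[\|\Phi\|_w]_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conditioning on $\FF_x$, we may assume that $\Phi$ is fixed and that only the gates of $\CC_x$ are random.
\begin{enumerate}[\upshape (a)]
\item
By independence, \eqref{E:transmitting}, and~\eqref{E:weights}, we have $[\kappa_F]_2\le\theta^{\#F}\le\theta^{1/2}w(F)$.
Minkowski's inequality gives $[K(\Phi)^2]_2\le\theta^{1/2}\|\Phi\|_w^2$, and $\theta^{1/4}=2^{-8}$.

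\item
Conjugation by a gate fixes $1$ and preserves the traceless operators on its cube.
So $T_x\Phi_F$ has components only in spaces $\HH_S$ such that the set of cubes of $\CC_x$ meeting $S$ is exactly $F$.
It follows that $\|T_x\Phi\|_w^2=\sum_F\|T_x\Phi_F\|_w^2$.

Fix $F$ and let $Y=Y(F)$.
For each $y\in Y$, fix one cube $C_y\in F$ whose corner has second coordinate $y$.
Consider a set $S$ as above with $x(S)=x+1$, and let $F'$ be its front.
Let $B$ be the set of $y\in Y$ such that $S$ misses at least one half of the right face of $C_y$.
For a cube of $\CC_x$ whose corner has second coordinate $y$, the two halves of the right face are covered by cubes of $\CC_{x+1}$ whose corners have second coordinates $y-1$ and $y+1$, respectively.
So $Y(F')$ is a successor of $(Y,B)$, and $w(F')\le h(Y,B)^{1/2}$.
Consequently
\[
	\|T_x\Phi_F\|_w^2\le\sum_{B\subseteq Y}h(Y,B)^{1/2}
	\Bigl\langle W\Phi_F,\ \prod_{y\in B}\Delta_{C_y}\prod_{y\in Y\setminus B}(1-\Delta_{C_y})\,W\Phi_F\Bigr\rangle .
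\]

Conjugate $\Delta_{C_y}$ by the action of its gate, and compress the result to the traceless operators on the left face of $C_y$.
This gives a self-adjoint operator with spectrum in $[0,\delta_{C_y}]$.
For different $y$, these operators act on different tensor factors of $\LL_{x,F}$, so they can be diagonalized simultaneously.
Since $h(Y,B)$ is nondecreasing in $B$, we obtain $\|T_x\Phi_F\|_w^2\le X_F\|\Phi_F\|^2$, where
\[
	X_F\colonequals\sum_{B\subseteq Y}h(Y,B)^{1/2}\prod_{y\in B}\delta_{C_y}\prod_{y\in Y\setminus B}(1-\delta_{C_y}).
\]

By Jensen's inequality, $X_F^2$ is at most the same sum with $h(Y,B)$ in place of $h(Y,B)^{1/2}$.
Taking expectations replaces each $\delta_{C_y}$ by its mean, which is at most $\theta$.
Using monotonicity in $B$ once more, and then Proposition~\ref{P:Lyapunov}, we get
\[
	\E X_F^2\le(\PP h)(Y)\le w(F)^2/256 .
\]
Minkowski's inequality now gives $[\|T_x\Phi\|_w^2]_2\le\|\Phi\|_w^2/16$.\qedhere
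\end{enumerate}
\end{proof}

\section{Bounding the resolvent}\label{S:resolvent}

\subsection{Absorbing walls}

Fix $z\in\C$ with $|z|<1$.
Let $\DD_x\colonequals\bigoplus_{x'<x}(\LL_{x'}^+\oplus\LL_{x'}^-)$, and let $P_x$ be the projection onto $\DD_x$.
By~\eqref{E:scattering}, $W$ restricts to an $\FF_x$-measurable unitary map
\begin{equation}\label{E:left system}
	\DD_x\oplus\LL_x^-\longrightarrow\DD_x\oplus\LL_x^+ .
\end{equation}

Let $f$ be a deterministic unit vector in $\LL_a^+$ or $\LL_a^-$ for some $a\in\Z$.
Write $f=f^++f^-$ with $f^\pm\in\LL_a^\pm$, so that one of the two terms is $0$.
Put $f^\sharp\colonequals f^++zWf^-\in\DD_a\oplus\LL_a^+$.
For $x\ge a$, define
\[
	\psi^x\colonequals(1-zWP_x)^{-1}f^\sharp .
\]
By~\eqref{E:left system} and the Neumann series, $\psi^x$ lies in $\DD_x\oplus\LL_x^+$ and is $\FF_x$-measurable.
Let $\Phi_x$ be its component in $\LL_x^+$.
We think of $\Phi_x$ as the wave absorbed by a wall at $x$.
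Since $P_x\to1$ strongly as $x\to\infty$,
\begin{equation}\label{E:limit}
	(1-zW)^{-1}f=f^-+(1-zW)^{-1}f^\sharp=f^-+\lim_{x\to\infty}\psi^x .
\end{equation}

Next we move the wall by one step.
Let $\xi_x$ and $v_x$ be the components of $\psi^{x+1}$ in $\LL_x^+$ and $\LL_x^-$, and put
\[
	\eta_x\colonequals P_x(\psi^{x+1}-\psi^x),\qquad\zeta_x\colonequals\xi_x-\Phi_x .
\]
Take the components of the equation $\psi^{x+1}=f^\sharp+zWP_{x+1}\psi^{x+1}$ in $\LL_x^-$, in $\LL_{x+1}^+$, and in $\DD_x\oplus\LL_x^+$.
From the last of these, subtract $\psi^x=f^\sharp+zWP_x\psi^x$.
The result is
\begin{equation}\label{E:step}
	v_x=zR_x\xi_x,\qquad\Phi_{x+1}=zT_x\xi_x,\qquad\eta_x+\zeta_x=zW(\eta_x+v_x).
\end{equation}
Taking norms in the third equation gives $\|\eta_x\|^2+\|\zeta_x\|^2\le\|\eta_x\|^2+\|v_x\|^2$, so
\begin{equation}\label{E:disk}
	\|\xi_x-\Phi_x\|\le\|R_x\xi_x\| .
\end{equation}
This is the hypothesis of Lemma~\ref{L:Weyl}.

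\begin{lemma}\label{L:decay}
For all $x\ge a$, we have $[\|\Phi_x\|_w]_4\le2^{-(x-a)}$.
\end{lemma}

\begin{proof}
Taking norms in $P_a\psi^a+(\Phi_a-f^+)=zW(P_a\psi^a+f^-)$ gives $\|\Phi_a-f^+\|\le\|f^-\|$.
So $\|\Phi_a\|_w\le\|\Phi_a\|\le1$.

Suppose that the bound holds for $x$.
Then $K(\Phi_x)$ is finite almost surely, by Lemma~\ref{L:average}\eqref{I:K}.
By \eqref{E:step}, \eqref{E:disk}, and Lemma~\ref{L:Weyl}\eqref{I:Weyl T},
\[
	\|\Phi_{x+1}\|_w\le\|T_x\Phi_x\|_w+\|T_x\zeta_x\|\le\|T_x\Phi_x\|_w+3K(\Phi_x).
\]
Since $\Phi_x$ is $\FF_x$-measurable, Lemma~\ref{L:average} yields
\[
	[\|\Phi_{x+1}\|_w]_4\le\Bigl(\frac14+\frac3{256}\Bigr)[\|\Phi_x\|_w]_4\le\frac12[\|\Phi_x\|_w]_4 .\qedhere
\]
\end{proof}

\subsection{The time-reversed wave}

Let $g=g^++g^-$ be a deterministic unit vector in $\LL_b^+$ or $\LL_b^-$, where $b\ge a$.
Put $g^\flat\colonequals g^-+\bar zW^*g^+$, and for $x\ge b$ define
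\[
	\chi^x\colonequals(1-\bar zW^*P_x)^{-1}g^\flat\in\DD_x\oplus\LL_x^- .
\]
Let $\Psi_x$ be the component of $\chi^x$ in $\LL_x^-$.
By Remark~\ref{R:reversal} and Lemma~\ref{L:decay}, $\Psi_x$ is $\FF_x$-measurable and
\begin{equation}\label{E:Psi}
	[\|\Psi_x\|_w]_4\le2^{-(x-b)} .
\end{equation}

\begin{lemma}\label{L:increment}
For all $x\ge b$, we have $\ip g{\psi^{x+1}-\psi^x}=\ip{\Psi_x}{v_x}$.
\end{lemma}

\begin{proof}
Inner products are conjugate-linear in the first variable.
Pair the equation $P_x\chi^x+\Psi_x=g^\flat+\bar zW^*P_x\chi^x$ with $\eta_x+v_x$.
By~\eqref{E:step}, this gives
\[
	\ip{P_x\chi^x}{\eta_x}+\ip{\Psi_x}{v_x}=\ip{g^-}{\eta_x+v_x}+\ip{g^+}{\eta_x+\zeta_x}+\ip{P_x\chi^x}{\eta_x}.
\]
On the other hand, $\psi^{x+1}-\psi^x=\eta_x+\zeta_x+v_x+\Phi_{x+1}$.
Here $g^-$ is orthogonal to $\zeta_x$, and $g^+$ is orthogonal to $v_x$.
Both are orthogonal to $\Phi_{x+1}$, because $b\le x$.
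\end{proof}

\subsection{The estimate}

\begin{proposition}\label{P:resolvent}
Let $a\le b$.
Let $f$ be a deterministic unit vector in $\LL_a^+$ or $\LL_a^-$, and let $g$ be a deterministic unit vector in $\LL_{b,F}^+$ or $\LL_{b,F}^-$.
Then for all $|z|<1$,
\[
	[\ip g{(1-zW)^{-1}f}]_2\le2^{8\#F+2}\,2^{-(b-a)} .
\]
The same bound holds with $W^*$ in place of $W$.
\end{proposition}

\begin{proof}
By \eqref{E:limit} and Lemma~\ref{L:increment},
\[
	\ip g{(1-zW)^{-1}f}=\ip g{f^-}+\ip g{\psi^b}+\sum_{x\ge b}\ip{\Psi_x}{v_x}.
\]
The first term vanishes unless $a=b$, and it has absolute value at most $1$.

The second term equals $\ip{g^+}{\Phi_b}$, so its absolute value is at most $w(F)^{-1/2}\|\Phi_b\|_w$.
By \eqref{E:weights} and Lemma~\ref{L:decay}, its $L^2$ norm is at most $2^{8\#F}2^{-(b-a)}$.

For the series, \eqref{E:step}, \eqref{E:disk}, and Lemma~\ref{L:Weyl}\eqref{I:Weyl R} give $|\ip{\Psi_x}{v_x}|\le4K(\Psi_x)K(\Phi_x)$ almost surely.
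By H\"older's inequality, Lemma~\ref{L:average}\eqref{I:K}, Lemma~\ref{L:decay}, and~\eqref{E:Psi},
\[
	[\ip{\Psi_x}{v_x}]_2\le4\,[K(\Psi_x)]_4\,[K(\Phi_x)]_4\le2^{-(x-b)}2^{-(x-a)} .
\]
The sum of these bounds over $x\ge b$ is $\frac43\cdot2^{-(b-a)}$.
Adding the three contributions proves the estimate.
The statement for $W^*$ follows from Remark~\ref{R:reversal}.
\end{proof}

\section{Haar-random gates}\label{S:Haar}

Fix a cube and a face $L$.
Let $U$ be a Haar-random gate, and write $\delta,\nu,\kappa$ for $\delta_L(U),\nu_L(U),\kappa_L(U)$.
Each face carries a Hilbert space of dimension $D\colonequals Q^2$, and the cube carries one of dimension $D^2=Q^4$.
Write $\|\cdot\|_\op$ for the operator norm and $\|\cdot\|_\HS$ for the unnormalized Hilbert--Schmidt norm.
For operators on the cube, $\|\cdot\|=\|\cdot\|_\HS/D$.

\subsection{Typical gates}

We use concentration of measure on the unitary group \cite[Theorem~5.17]{Meckes} in the following form.
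There is an absolute constant $c>0$ such that, for $n\ge4$ and $s>0$, every function $\varphi\colon\operatorname{U}(n)\to\mathbb R$ that is $\lambda$-Lipschitz for $\|\cdot\|_\HS$ satisfies
\[
	\Prob(\varphi\ge\E\varphi+s)\le\exp(-cns^2/\lambda^2).
\]

\begin{lemma}\label{L:typical}
There is an absolute constant $c_1$ such that $\Prob(\delta>c_1/Q^2)\le2e^{-Q^4}$.
\end{lemma}

\begin{proof}
Let $\pi$ be either $\pi_{L'_1}$ or $\pi_{L'_2}$.
Fix a traceless operator $A$ on $L$ with $\|A\|=1$, and put $\varphi(U)\colonequals\|\pi(U^*AU)\|$.
The unitary group acts irreducibly on the traceless operators on the cube, so Schur's lemma gives
\[
	\E\varphi^2=\frac{Q^6-1}{Q^8-1}\le Q^{-2}.
\]
Since $\|A\|_\op\le Q$, the Lipschitz constant of $\varphi$ is at most $2Q/D=2/Q$.
Hence $\Prob(\varphi\ge(1+s)/Q)\le\exp(-cQ^4s^2/4)$ for all $s>0$.

The unit sphere of the space of traceless operators on $L$ has a $\frac12$-net of size at most $25^{Q^4}$.
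The norm of a linear map is at most twice its maximum on this net.
Choose $s$ so that $cs^2/4\ge1+\log25$.
Then the map $A\mapsto\pi(U^*AU)$ has norm at most $2(1+s)/Q$, except with probability at most $e^{-Q^4}$.
Since $\Delta_L\le\pi_{L'_1}+\pi_{L'_2}$, we may take $c_1=8(1+s)^2$.
\end{proof}

\subsection{Nearly reflecting gates}

\begin{lemma}\label{L:negative}
If $D\ge40$, then $\E(1-\nu)^{-4}\le D^{48}+4$.
\end{lemma}

\begin{proof}
Let $V=U^*$, which is also Haar-distributed.
Let $0<s\le D^{-6}$, and suppose that $1-\nu\le s^2$.
Then there is a traceless $A\in M_D(\C)$ with $\|A\|=1$ such that $X\colonequals V(A\otimes1)V^*$ is within $s$ of $\pi_{L'}X\equalscolon A'\otimes1$ in the norm $\|\cdot\|$.
The maps involved commute with taking adjoints, so we may take $A$ to be Hermitian.

After changing the sign of $A$ if necessary, $A$ has a unit eigenvector $e$ with eigenvalue $\lambda\ge1$.
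Since $A'$ is Hermitian and traceless, it has a unit eigenvector $e'$ with eigenvalue $\mu\le0$.
Consider the $D\times D$ matrix
\[
	M(e,e')\colonequals(e'\otimes1)^*\,V\,(e\otimes1).
\]
We have $(\lambda-\mu)M(e,e')=(e'\otimes1)^*(X-A'\otimes1)V(e\otimes1)$, so $\|M(e,e')\|_\HS\le sD$.
Replace $e$ and $e'$ by nearby points of a fixed $s$-net in the unit sphere of $\C^D$, of size at most $(3/s)^{2D}$.
After this replacement, $\|M(e,e')\|_\HS\le\rho\colonequals3sD$.

Now fix $e$ and $e'$, and let $b_1,\ldots,b_D$ be the standard basis of $\C^D$.
Reveal the vectors $V(e\otimes b_j)$ for $j=1,\ldots,\lceil D/2\rceil$ in turn.
Each is uniform on the unit sphere of the orthogonal complement of the previous ones.
That complement meets $e'\otimes\C^D$ in a subspace of dimension at least $D/2$.
For a uniform unit vector in $\C^n$, the squared length of its projection onto a subspace of dimension $r<n$ has the beta distribution with parameters $(r,n-r)$.
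It is therefore at most $\rho^2$ with probability at most $\binom{n-1}r\rho^{2r}\le(n\rho^2)^r$.
Since $n\le D^2$ and $D\rho\le1$, we conclude that
\[
	\Prob(\|M(e,e')\|_\HS\le\rho)\le(D\rho)^{D^2/2}.
\]

Sum over the two nets, and use $3/s\le s^{-2}$ and $3sD^2\le s^{1/2}$:
\[
	\Prob(1-\nu\le s^2)\le(3/s)^{4D}(3sD^2)^{D^2/2}\le s^{D^2/4-8D}\le s^{10}.
\]
Thus $\Prob((1-\nu)^{-4}\ge y)\le y^{-5/4}$ for $y\ge D^{48}$.
Integrating over $y$ proves the lemma.
\end{proof}

\begin{proposition}\label{P:Haar}
There is an absolute constant $Q_0$ such that independent Haar-random gates are transmitting whenever $Q\ge Q_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:typical}, $\E\delta\le c_1/Q^2+2e^{-Q^4}$.
The same bound holds for $U^*$, which has the same distribution as $U$.

Suppose that $Q^2\ge\max(40,2c_1)$.
When $\delta\le c_1/Q^2$, we have $\kappa^2\le4c_1/Q^2$, because $\nu\le\delta$.
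On the complementary event, use $\kappa^2\le(1-\nu)^{-2}$, the Cauchy--Schwarz inequality, and Lemma~\ref{L:negative}.
This gives
\[
	\E\kappa^2\le4c_1/Q^2+(Q^{96}+4)^{1/2}\bigl(2e^{-Q^4}\bigr)^{1/2}.
\]
Both bounds depend only on $Q$ and tend to $0$ as $Q\to\infty$.
\end{proof}

\section{Mixing and thermalization}\label{S:proofs}

\subsection{Correlations and spectrum}

\begin{proof}[Proof of Theorem~\ref{T:mixing}]
Take $Q_0$ as in Proposition~\ref{P:Haar}, so that the gates are transmitting.
\begin{enumerate}[\upshape (a)]
\item
The even cubes, the odd cubes, and condition~\eqref{E:transmitting} are preserved by cyclic permutations of the coordinates and by the reflections $x_i\mapsto1-x_i$.
So we may assume that $\dist(S,S')=|x(S')-x(S)|$.
The sum to be bounded is unchanged if $A$ and $B$ are interchanged, so we may also assume that $x(S)\le x(S')$.

Let $f=(A,0)$ and $g=(B,0)$.
The front of $S'$ has at most $k$ cubes.
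For $0<r<1$, Parseval's identity and Proposition~\ref{P:resolvent} give
\[
	\E\sum_{t\ge0}r^{2t}|\ip g{W^tf}|^2
	=\int_0^{2\pi}\E\,|\ip g{(1-re^{i\vartheta}W)^{-1}f}|^2\,\frac{d\vartheta}{2\pi}
	\le2^{16k+4}\,4^{-\dist(S,S')}.
\]
Let $r\to1$, and add the same bound for $W^*$.
Since $\ip g{W^{2t}f}=\ip B{\alpha^tA}$, the result follows.

\item
Choose an orthonormal basis of each $\HH_S$ with $S\ne\emptyset$.
Together they form a countable basis of $\HH^\circ$.
By~\eqref{I:sum}, almost surely the spectral measure of every basis vector has square-summable Fourier coefficients, and hence is absolutely continuous.
The vectors with absolutely continuous spectral measure form a closed subspace, so this subspace is all of $\HH^\circ$.
Mixing follows from the Riemann--Lebesgue lemma.\qedhere
\end{enumerate}
\end{proof}

\subsection{Product states and eigenstates}

\begin{proof}[Proof of Theorem~\ref{T:thermal}]
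Every traceless local operator is a finite linear combination of the basis vectors chosen above.
So it suffices to prove each statement almost surely for one such vector $A\in\HH_S$.
\begin{enumerate}[\upshape (a)]
\item
We may assume that $k\ge\#S$.
If $\dist(S,S')=r$, then $S'$ lies within distance $r$, in the supremum norm, of the smallest box containing $S$.
So the number of basis vectors in spaces $\HH_{S'}$ with $\#S'\le k$ and $\dist(S,S')=r$ is at most polynomial in $r$.
Summing Theorem~\ref{T:mixing}\eqref{I:sum} over these vectors and over $r$ shows that $\E\sum_t\|\Pi_k\alpha^tA\|^2<\infty$.

\item
Let $u$ be a uniform unit vector in $\C^q$.
For traceless $X,X'\in M_q(\C)$, we have
\[
	\E\ip u{Xu}=0\qquad\text{and}\qquad\E\,\overline{\ip u{Xu}}\,\ip u{X'u}=\frac{\tau(X^*X')}{q+1}.
\]
Hence a local operator $X$ with components $X_{S'}\in\HH_{S'}$ satisfies
\[
	\E_\omega|\omega(X)|^2=\sum_{S'}(q+1)^{-\#S'}\|X_{S'}\|^2 .
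\]
For $X=\alpha^tA$, the right side is at most $\|\Pi_k\alpha^tA\|^2+(q+1)^{-k}$.
Let $t\to\infty$, using~\eqref{I:growth}, and then let $k\to\infty$.

\item
Let $M=\lfloor m/4\rfloor$ and $\overline A=M^{-1}\sum_{t=0}^{M-1}\alpha^tA$.
In one period, the support of an operator grows by at most $2$ in each coordinate direction.
So for large $m$, the circuit in the box and the infinite circuit have the same effect on $A$ during $M$ periods.
Therefore $\ip{e_i}{Ae_i}=\ip{e_i}{\overline Ae_i}$ for each $i$, and
\[
	\frac1n\sum_{i=1}^n|\ip{e_i}{Ae_i}|^2\le\|\overline A\|^2
	\le\frac1M\sum_{|t|<M}|\ip A{\alpha^tA}|
	\le\Bigl(\frac2M\sum_{t\in\Z}|\ip A{\alpha^tA}|^2\Bigr)^{1/2}.
\]
The last series converges almost surely, by Theorem~\ref{T:mixing}\eqref{I:sum}.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}
Haar measure was used only through Proposition~\ref{P:Haar}.
Thus both theorems hold for every transmitting family of gates, identically distributed or not.
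For example, they hold for independent gates whose densities with respect to Haar measure are at most a given constant, once $Q$ is large enough in terms of that constant.
\end{remark}

\subsection{The remaining cases}

Inequality~\eqref{E:disk} allows everything behind the front to act as an arbitrary contraction.
This is what makes the argument insensitive to rare regions, but it discards the scrambling that takes place behind the front.
A proof for small $Q$ may have to use that scrambling.
In one dimension, the front is always a single gate, and our recursion gives no gain for any $q$.

\begin{question}
Does Theorem~\ref{T:mixing}\eqref{I:ac} hold for $d=q=2$?
Does it hold for $d=1$ and large $q$?
\end{question}

\end{document}
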